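\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\p}{\partial}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\val}{val}

\title[Moduli spaces of fillings]{On the moduli space of Liouville fillings of a planar spinal open book}
\author{Claude}
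\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the weak homotopy type of the moduli space of Liouville fillings of any closed contact $3$-manifold supported by a spinal open book with planar pages. It is a Hurwitz space of nearly Lefschetz fibrations, completed by letting singular fibers collide as long as no closed curve is created. For exact fillings, this strengthens the classification theorem of Lisi, Van Horn-Morris and Wendl from a bijection to a weak homotopy equivalence, with no amenability hypothesis. The compactly supported symplectomorphism group of each filling is thus weakly equivalent to the loop space of a component of the Hurwitz space. For the $D_k$ Milnor fiber we obtain the Artin group of type $D_k$. Other fillings give $\Omega S^{2n-3}$ and a free group of infinite rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

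A spinal open book \cite{LVW1} divides a $3$-manifold into a \emph{spine} $\Sigma\times S^1$ and a \emph{paper}, which is fibered by \emph{pages}. Lisi, Van Horn-Morris and Wendl \cite{LVW2} proved that if the pages are planar and the decomposition is \emph{Lefschetz-amenable}, then deformation classes of fillings correspond to classes of Lefschetz fibrations. Such a bijection describes the connected components of a moduli space of fillings. Our goal is to describe the whole homotopy type of this space, for every planar spinal open book. Its components are classifying spaces of symplectomorphism groups, so the result computes those groups as well.

\subsubsection*{Main ideas and difficulties}

As usual, an almost complex structure on a filling determines a singular foliation by holomorphic pages. Families of arbitrary dimension cannot be made generic in the way that paths can, so we must allow every degeneration of a page. This includes non-reduced curves and high tangencies to the vertebrae, and the foliation need not be smooth near such curves.

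We avoid analyzing the degenerations by cutting the base along circles of regular values. This reduces the problem to showing that a neighborhood of a single singular fiber has a contractible moduli space. That moduli space depends only on the contact boundary of the neighborhood, so we may compute it with a different open book. For a nodal fiber transverse to the vertebrae, we destabilize until the monodromy is trivial. For any other fiber, we construct a second fibration with only nodal singularities and apply the case already proved.

\subsubsection*{Outline of the paper}

The rest of \S1 states the results and works out examples. In \S2 we collect facts about holomorphic spheres, and in \S3 we replace Liouville forms by almost complex structures. The cutting argument is in \S4. We treat Lefschetz fibrations in \S5 and the general case in \S6.

\subsection{Some remarks on earlier work}

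The classification of \cite{LVW2} extends Wendl's theorem on planar open books \cite{We}. Min, Roy and Wang \cite{MRW} treated the non-amenable case. They showed that every minimal strong filling is a \emph{nearly Lefschetz fibration}, that is, the complement of a multisection in the sense of Baykur and Hayano \cite{BH}. Breen, Roy and Wang \cite{BRW} then proved that these carry canonical Stein structures, which in the planar case are determined up to Stein homotopy by their symplectic deformation classes. These classifications are all at the level of connected components.

Compactly supported symplectomorphism groups have been computed for particular Stein surfaces. These include $\CC^2$ \cite{Gr}, $T^*S^2$ \cite{Se1}, $T^*T^2$ \cite{We}, $T^*\mathbb{R}P^2$ \cite{Ev}, the $A_k$ Milnor fibers \cite{Ev,Wu} and the rational homology balls $B_{p,q}$ \cite{ABH}. Li and Wu \cite[Problem 3.7]{LW} asked whether Dehn twists generate the symplectic mapping class groups of all $ADE$ Milnor fibers. We know of no previous answer for type $D$, and of no previous computation covering all planar fillings.

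Several of our tools are borrowed. We cap off the pages as in \cite{LiW}, and we use Thurston's trick as in \cite{LVW1}. Comparing symplectomorphism groups with spaces of complex structures goes back to Gromov \cite{Gr} and Kronheimer \cite{Kr}. The completion of the Hurwitz space is modeled on Fox's completion of a covering \cite{Fox}.

\subsection{Classification of families of fillings}\label{sec:class}

We use the terminology of \cite{LVW1}. Throughout, $(M,\xi)$ is a closed connected contact $3$-manifold supported by a spinal open book $\bpi$ whose pages have genus zero. By \cite[Theorem 1.5]{LVW2}, this covers every strongly fillable contact manifold that contains a partially planar domain.

Fix a contact form $\alpha$. For a compact connected $4$-manifold $W$ with a boundary collar $(-\epsilon,0]\times M$, let $\Lambda(W)$ be the space of Liouville forms equal to $e^t\alpha$ near $\p W$. The \textbf{moduli space of Liouville fillings} is
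\[
\cL(M,\xi)=\coprod_W \Lambda(W)_{h\Diff_\p(W)} .
\]
The union is over diffeomorphism classes relative to the boundary. The subscript $h$ denotes the Borel construction, and the subscript $\p$ means that maps are the identity near the boundary. By Moser's argument, the component of $(W,\lambda)$ is weakly equivalent to $B\Symp_\p(W)$. The group $\Symp_\p(W)$ is weakly equivalent to the compactly supported symplectomorphism group of the completion of $W$.

Regard the paper as a bundle with connected fibers over a union of circles $\Gamma$. Capping the pages with disks gives an $S^2$-bundle $\phi:Y\to\Gamma$. Attaching $\Sigma\times\DD^2$ to $W$ along the spine gives a manifold $X$ with boundary $Y$, containing the surface $S=\Sigma\times\{0\}$. We call $(X,S)$ a \textbf{framed pair}. Its structure consists of:
\begin{itemize}
\item a collar $(-\epsilon,0]\times(Y,\p S)$;
\item a trivialization of the normal bundle of $S$;
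\item an isotopy class of diffeomorphisms $\Sigma\to S$.
\end{itemize}
The last two are standard in the collar.

\begin{defn}
Let $B$ be a compact connected oriented surface with collared boundary $\Gamma$. A \textbf{ruling} of $\bpi$ over $B$ consists of a framed pair, a smooth map $\Pi:X\to B$ equal to $(t,\phi)$ near $Y$, and a finite set $Q\subset\mathring B$ of \textbf{singular values}, such that:
\begin{enumerate}
\item over $B\setminus Q$, $\Pi$ is an $S^2$-bundle whose fibers meet $S$ positively and transversely;
\item complex structures are given near $Q$ and $\Pi^{-1}(Q)$ that make $\Pi$ and $S$ holomorphic, and each fiber over $Q$ is reducible or tangent to $S$;
\item $S$ meets every irreducible component of every fiber.
\end{enumerate}
A ruling has \textbf{Lefschetz type} if $\Pi|_S$ is unbranched. It is \textbf{simple} if each singular fiber either has one node and contains no branch point of $\Pi|_S$, or is smooth with one simple tangency to $S$.
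\end{defn}

Removing a neighborhood of $S$ from a ruling of Lefschetz type gives an allowable bordered Lefschetz fibration. From a simple ruling it gives a positive allowable nearly Lefschetz fibration, whose exotic fibers come from the tangencies.

We identify rulings that are isomorphic over the identity of $B$. A \textbf{deformation} is a smooth family of rulings, in which singular fibers may split or collide.

\begin{defn}
A \textbf{disk system} for a ruling $h$ is a union $\bD$ of disjoint closed disks $D_q\subset \mathring B$, one centered at each $q\in Q$. Let $U(h,\bD)$ be the set of rulings that can be deformed to $h$ with all singular values staying in $\mathring\bD$. Identify $h'$ with $h$ if $h'\in U(h,\bD)$ for every $\bD$. The resulting set, with the sets $U(h,\bD)$ as a basis for its topology, is the \textbf{completed Hurwitz space} $\cH_B$.
\end{defn}

The simple rulings form a covering of a configuration space of $B$ (Lemma~\ref{lem:cone}). This is the usual Hurwitz space, on whose fiber braids act by Hurwitz moves. The completion adds one point for each collision permitted by condition (3).

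The mapping class group of $B$ permutes the components of $\cH_B$ freely (Lemma~\ref{lem:base}). Let $\cH(\bpi)$ be the union of one component from each orbit, with $B$ ranging over all genera.

\begin{thm}\label{thm:main}
For every planar spinal open book $\bpi$ supporting $(M,\xi)$, there is a weak homotopy equivalence
\[
\cL(M,\xi)\simeq\cH(\bpi).
\]
In particular, every Liouville filling $W$ is the complement of a neighborhood of $S$ in some ruling $h$ over some $B$, up to deformation relative to the boundary, and
\[
\Symp_\p(W)\simeq\Omega(\cH_B,h).
\]
\end{thm}

In the setting of \cite{LVW2}, the right hand side is a manifold with explicit charts. Call a multicurve in the page $P$ \textbf{allowable} if every component of its complement contains a component of $\p P$.

\begin{thm}\label{thm:charts}
The rulings of Lefschetz type form a union of components of $\cH_B$. They form all of $\cH_B$ if $\bpi$ is Lefschetz-amenable.

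A point of Lefschetz type is equivalent to a finite set $Q$ together with an isomorphism class of $P$-bundles over $B\setminus Q$, relative to the boundary, whose monodromy around each $q\in Q$ is the product of the positive Dehn twists along a nonempty allowable multicurve $c_q$. Moving one critical value for each curve gives a homeomorphism
\[
U(h,\bD)\cong\prod_{q\in Q}(\mathring D_q)^{c_q}.
\]
\end{thm}

Here the vertical boundary of a bundle is identified with the paper. Its horizontal boundary, extended over $Q$, is identified with the spine up to isotopy of $\Sigma$.

\begin{remark}
Our results concern exact fillings. We do not determine the higher homotopy groups of spaces of Stein structures or of non-exact fillings. For non-exact forms the answer is different in general, since the squared Dehn twist of $T^*S^2$ becomes trivial after a non-exact perturbation \cite{Se2}.
\end{remark}

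\subsection{Symplectomorphism groups}

\begin{cor}
Let $h$ be a simple ruling for $W$ with $N$ singular fibers. Then $\pi_0\Symp_\p(W)$ is a quotient of the stabilizer of $h$ in the braid group $\Br_N(B)$. If $h$ has Lefschetz type, the kernel is normally generated by the squared half twists along those arcs in $B$ whose two vanishing cycles are disjoint and not isotopic.
\end{cor}

\begin{proof}
The stabilizer is the fundamental group of the covering formed by the simple rulings. It surjects onto $\pi_1(\cH_B,h)$ by the genericity argument in the proof of Proposition~\ref{prop:components}. In the charts of Theorem~\ref{thm:charts}, the non-simple locus is a union of complex hyperplanes, so the kernel is normally generated by their meridians. Two disjoint essential curves in a planar surface form an allowable multicurve exactly when they are not isotopic.
\end{proof}

The next corollary covers the fillings of circle bundles over orientable surfaces classified in \cite[\S1.6]{LVW2}, whenever the Euler number is positive.

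\begin{cor}
Let $W\to B$ be an allowable Lefschetz fibration with annulus fibers and $N\ge1$ critical points, whose monodromy does not exchange the two boundary circles. Then $\Symp_\p(W)$ is weakly equivalent to the discrete group
\[
\ker\big(\Br_N(B)\to H_1(B;\ZZ)\big).
\]
For $N=1$ and $\chi(B)<0$, this is a free group of infinite rank.
\end{cor}

\begin{proof}
All vanishing cycles are isotopic, so no collisions are allowed. The component of $\cH_B$ is therefore a covering of the aspherical configuration space of $N$ points in $B$. The page has mapping class group $\ZZ$, so for fixed $Q$ and fixed horizontal boundary the bundles in Theorem~\ref{thm:charts} form a torsor over $H^1(B,\p B;\ZZ)\cong H_1(B;\ZZ)$. A braid acts by adding its total homology class. For $N=1$, the kernel is the commutator subgroup of $\pi_1(B)$.
\end{proof}

\begin{cor}
For $n\ge3$, let $W_n$ be the Lefschetz fibration over $\DD^2$ whose fiber is the $n$-holed sphere and whose vanishing cycles are the $n$ boundary-parallel curves. This is a Stein structure on the disk bundle over $S^2$ with Euler number $-n$. Then $\Symp_\p(W_n)\simeq\Omega S^{2n-3}$.
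\end{cor}

\begin{proof}
Hurwitz moves only permute the $n$ curves, and a subset of them is allowable exactly when it is proper. The component of the Hurwitz space is thus $(\mathring\DD^2)^n$ minus the thin diagonal.
\end{proof}

Our last example is not Lefschetz-amenable.

\begin{cor}
For $k\ge4$, the compactly supported symplectomorphism group of the $4$-dimensional $D_k$ Milnor fiber is weakly equivalent to the Artin group of type $D_k$.
\end{cor}

\begin{proof}
Consider triples $(z_0,\Delta,\gamma)$, where $z_0\in\mathring\DD^2$, $\Delta$ is a monic polynomial of degree $k$ with roots in $\mathring\DD^2$, and $\gamma^2=-\Delta(z_0)$. Put $R=(\Delta+\gamma^2)/(z-z_0)$ and
\[
X=\{a^2-(z-z_0)b^2+2\gamma bc-R(z)c^2=0\}\subset\DD^2\times\CC P^2,\qquad S=\{c=0\}.
\]
The triples form a contractible space, which lets us identify all the boundaries. The conic bundle $X\to\DD^2$ has discriminant $\Delta$, so it is a ruling on the set $\cP$ of triples where $\Delta$ has simple roots.

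The surfaces $X\setminus S$ form the versal deformation of the $D_k$ singularity. The domains $\{|z|\le1,\ |b/c|\le\text{const}\}$ are Milnor fibers, since for small parameters their boundaries are transverse to the weighted Euler field. Writing the roots of $\Delta$ as $z_0+y_i^2$ shows that $\cP\simeq\{y_i\ne\pm y_j\}/W(D_k)$. This is a classifying space for the Artin group \cite{Bri}. It remains to show that $\cP$ maps homeomorphically onto a component $\cH'$ of $\cH_{\DD^2}$.

Since $S$ has degree two, every fiber of a ruling in $\cH'$ has at most two components. So the only possible collision is between one node and the branch point. The map $\cP\to\{(z_0,\Delta)\}$ is a double cover branched along these collisions, and it factors through $\cH'$. The simple rulings in $\cH'$ form a connected covering by Proposition~\ref{prop:components}, which therefore has degree one or two.

Suppose the degree is one. Then a loop that moves the $i$th node once around $z_0$ gives a diffeomorphism of the filling $W$ relative to the boundary. It exchanges the two components $E_i$ and $F-E_i$ of the $i$th nodal fiber and preserves the components of the others. Now $H_2(W)$ consists of the classes $mF+\sum b_jE_j$ with $2m+\sum b_j=0$, so it is the negative definite $D_k$ lattice. The diffeomorphism changes the sign of $b_i$ alone, and so acts nontrivially on the discriminant group $H_1(\p W)$. This is impossible.

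Thus $\cP\to\cH'$ is a homeomorphism over the simple rulings. On both sides, the remaining points and their neighborhoods correspond to the ends of this covering around the collisions. Hence the map is a homeomorphism.
\end{proof}

\section{Generalities on holomorphic spheres}

\subsection{Spaces of almost complex structures}

Spaces of objects that are standard near a given set carry the direct limit topology. Up to homotopy, a map from a compact manifold to one of our Borel constructions is a smooth family of the objects in question. We use the following standard facts.
\begin{itemize}
\item Forgetting a datum is a weak equivalence if it ranges over a nonempty convex set defined by open conditions, or over the sections of a bundle with contractible fibers. This applies to taming forms, and to tame almost complex structures that preserve a given symplectic subbundle.
\item For a compact surface $A$ with nonempty boundary, $\Diff_\p(A)\to\Homeo_\p(A)$ is a weak equivalence and the components are weakly contractible \cite{ES,Ham}. Homeomorphisms of surfaces can consequently be smoothed in families \cite{KS}.
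\item Attaching a Liouville cobordism induces a map between the spaces $\cL$. It is a weak equivalence if the cobordism is Liouville homotopic to a trivial one. In particular, $\cL(M,\xi)$ depends only on the contactomorphism type of $(M,\xi)$.
\end{itemize}

\begin{defn}
An almost complex structure $J$ on a framed pair $(X,S)$ is \textbf{admissible} if $S$ and the spheres of the collar near $Y$ are $J$-holomorphic, and $J$ is tamed by a closed $2$-form Poincar\'e dual to $S$. Let $\cJ(X)$ be the space of admissible structures and $G(X)$ the automorphism group of the framed pair. Set
\[
\cM(\bpi)=\coprod_X\cJ(X)_{hG(X)}.
\]
\end{defn}

The following form of Thurston's trick shows that admissibility survives any change of $J$ over regular fibers that keeps them and $S$ holomorphic.

\begin{lemma}\label{lem:patch}
Let a compact almost complex $4$-manifold $(X,J)$ be covered by open sets $X_0$ and $X_1$. Suppose $\Pi:X_0\to B_0$ is an $S^2$-bundle with $J$-holomorphic fibers, and $X_0\cap X_1$ is a union of fibers. Let $\tau$ be a closed $2$-form with positive integral over the fibers, which on $X_1$ is cohomologous to a form taming $J$. Then $J$ is tamed by $\tau+d\beta+\Pi^*\sigma$ for some $1$-form $\beta$ and some compactly supported $2$-form $\sigma$ on $B_0$.
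\end{lemma}

\begin{proof}
Choose $\beta_1$ so that $\tau+d\beta_1$ tames $J$ on $X_1$. By a partition of unity on $B_0$, choose $\beta_0$ so that $\tau+d\beta_0$ is positive on the fibers. Let $\chi$ be a cutoff function, constant on fibers, with $\chi$ supported in $X_1$ and $1-\chi$ supported in $X_0$. For $\beta=\chi\beta_1+(1-\chi)\beta_0$, the form $\tau+d\beta$ is positive on all fibers and tames $J$ off the support of $1-\chi$.

Take $\sigma\ge0$, positive over this support. Then $\Pi^*\sigma(v,Jv)\ge0$ everywhere, and over the support it is at least a constant times $|d\Pi(v)|^2$. A large multiple of $\sigma$ therefore works.
\end{proof}

If $\Pi$ extends to a continuous map from $X$ to a surface with boundary, then $\Pi^*\sigma$ is exact. In that case the taming form is cohomologous to $\tau$.

\subsection{The singular foliation}

\begin{lemma}\label{lem:fol}
Each admissible $J$ determines a compact oriented surface $B_J$ with boundary $\Gamma$ and a continuous map $\Pi_J:X\to B_J$ extending the collar projection, with the following properties.
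\begin{enumerate}
\item Each fiber is a tree of embedded $J$-holomorphic spheres meeting transversely, and $S$ meets each of these spheres.
\item All but finitely many fibers are spheres transverse to $S$. Near these, $\Pi_J$ is a smooth bundle that depends smoothly on $J$.
\item The surfaces $B_J$ form a topological fiber bundle over $\cJ(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Attach a copy of $\DD^2\times S^2$ to each component of $Y$, and extend $J$ so that the new spheres are holomorphic. By Lemma~\ref{lem:patch}, the extension is tamed. The closed manifold contains an embedded holomorphic sphere $F$ of square zero, so it is rational or ruled \cite{McD}. By the light cone lemma, all the collar spheres are homologous to $F$.

For an arbitrary tamed $J$ in this situation, the $J$-holomorphic subvarieties in the class $[F]$ are trees of embedded spheres \cite[Theorem 1.5]{LZ}. Exactly one passes through each point, finitely many are reducible, and they form a closed surface \cite[Theorems 1.2, 1.3 and \S2]{Zh}. Removing the caps gives $B_J$. Each component of a fiber has positive area, and hence meets $S$.

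By positivity of intersections, $S\to B_J$ is open with finite fibers. It is thus a branched cover, by Sto\"ilow's theorem, so only finitely many fibers are tangent to $S$. The rest of (2) is automatic transversality \cite{HLS}.

Every fiber has a component of multiplicity one (see the next proof). A small holomorphic disk transverse to it gives a chart of $B_J$, which by Gromov compactness varies continuously with $J$. So the surfaces $B_J$ are the fibers of a proper topological submersion, and this is a bundle \cite{KS}.
\end{proof}

Define the \textbf{weight} of a fiber $C$ with $m$ components to be
\[
(m-1)+\big(S\cdot F-\#(S\cap C)\big).
\]
It is positive exactly for the singular fibers. The total weight over a disk $D$ with regular boundary is determined by the Euler characteristics of $\Pi_J^{-1}(D)$ and $S\cap\Pi_J^{-1}(D)$. It is therefore invariant under deformations that keep $\p D$ regular.

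The next lemma is a variant of an approximation result of Sikorav \cite{Sik}.

\begin{lemma}\label{lem:approx}
Let $J$ be admissible. There is a deformation of $(S,J)$ through admissible structures, supported arbitrarily near the singular fibers, after which the singular fibers are the same and $J$ is integrable near them. Along a path of structures with only simple singular fibers, this can be done smoothly, leaving fixed any endpoint that is already integrable near those fibers.
\end{lemma}

\begin{proof}
Let $C=\sum m_vC_v$ be a singular fiber. Plumb holomorphic line bundles over the $C_v$ to obtain a complex surface $N$ containing a copy of $C$, with the same self-intersection numbers. We have $C\cdot C_v=0$ and $K\cdot C=-2$. So if $C$ is reducible, adjunction provides a component that is an exceptional sphere. Contracting it and repeating, we reach a smooth rational curve of square zero. Hence $C$ is a fiber of a holomorphic map from $N$ to a disk, obtained from a product by blowups. In particular, some $m_v$ equals $1$.

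Identify neighborhoods of the two copies of $C$ by a diffeomorphism that is biholomorphic on each $C_v$. We can make it complex linear at the nodes, at $S\cap C$, and along $C$ outside tiny neighborhoods of the nodes. This gives an integrable structure $J_0$ that is as $C^0$-close to $J$ as we like near $C$.

At a point of $S\cap C$, use $J_0$-holomorphic coordinates in which the branches of $C$ are axes. There $S$ is a graph $v=\kappa u^a+O(|u|^{a+1})$ with $\kappa\neq0$, by the similarity principle. Cutting off the error term near $u=0$ is a $C^1$-small isotopy of $S$ that preserves its local intersection numbers with $C$. Now change $J$ by a $C^0$-small amount, so that $S$ is holomorphic and $J=J_0$ on a much smaller neighborhood of $C$. The original form still tames $J$. The weight of $C$ is unchanged, so no other singular fibers appear.

For simple fibers, the holomorphic model $N$ is standard and the fibers move smoothly along the path, by automatic transversality. The choices made above are parametrizations of the components, isomorphisms of normal bundles, tubular neighborhoods and germs of $S$. They range over connected spaces, which gives the last statement.
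\end{proof}

\section{A convex model of the end}

Let $w$ be a normal coordinate near $S$ that induces the framing and is independent of $t$ in the collar. Call a germ $J_0$ of almost complex structure along $S\cup Y$ \textbf{good} if:
\begin{enumerate}
\item $w$ and the collar projection $(t,\phi)$ are $J_0$-holomorphic;
\item there is a plurisubharmonic function $\psi$ near $S\cup Y$ that is strictly subharmonic on $S$, negative off $Y$, and equal to $e^t-1$ near $Y$.
\end{enumerate}
The \emph{product germ} is good. It equals $j\oplus i$ on $\Sigma\times\DD^2$ for a suitable complex structure $j$, and on the collar it is defined by a fiberwise complex structure and a connection that is trivial near $S$.

A ruling over the disk that is holomorphic everywhere also has a good germ, for a holomorphic defining function $w$. Here we take for $\psi$ the regularized maximum of $|\Pi|-1$ and $\epsilon\rho_0-\epsilon'$, where $\rho_0$ is strictly plurisubharmonic near $S$ and $\epsilon\ll\epsilon'\ll1$.

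\begin{prop}\label{prop:end}
There is a weak equivalence $\cM(\bpi)\simeq\cL(M,\xi)$. Moreover, suppose a ruling over the disk is holomorphic everywhere. Then its component in $\cM(\bpi)$ is weakly equivalent to $B\Symp_\p(\Omega)$, where $\Omega$ is the Stein domain obtained by removing a thin tube $\{|w|<\delta\}$ and rounding corners.
\end{prop}

\begin{proof}
Fix a good germ $J_0$. Let $\cJ^Y\subset\cJ(X)$ consist of the structures equal to $J_0$ near $Y$, and $\cJ^0\subset\cJ^Y$ of those equal to $J_0$ near $S\cup Y$.

\textsl{Step 1: Normalizing $J$.}
By Lemma~\ref{lem:patch}, we may change $J$ in a thin collar in any way that keeps the spheres and $S$ holomorphic. So $\cJ^Y\subset\cJ(X)$ is a weak equivalence.

Next, $\cJ^Y$ is weakly equivalent to the space of symplectic forms dual to $S$ that are positive on $S$ and tame $J_0$ along $Y$. Likewise, $\cJ^0$ is weakly equivalent to the subspace of forms that also tame $J_0$ along $S$.

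Given a compact family of forms $\omega$ in the larger space, let $\tau\ge0$ be a Thom form of $S$ pulled back by $w$. Choose its support so thin that the level sets of $w$ there are $\omega$-positive. For $s\ge0$, the form $(\omega+s\tau)/(1+s)$ is then symplectic and dual to $S$. It tames $J_0$ wherever $\omega$ did, and it tames $J_0$ along $S$ when $s$ is large. Hence $\cJ^0\subset\cJ^Y$ is a weak equivalence.

Put $Z=X\setminus(S\cup Y)$. The inclusion $\Diff_c(Z)\to G(X)$ is a weak equivalence, by the tubular neighborhood theorem and the contractibility of the identity component of $\Diff_\p(\Sigma)$.

\textsl{Step 2: Convex functions.}
Choose a function $\rho_1$ that equals $|w|^2-\log|w|^2$ near $S$ and is strictly subharmonic on each punctured collar sphere. On one sphere, it is obtained as a regularized maximum of this germ with a suitable Green's function. The general case follows by a partition of unity on the base.

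The Levi form of $\rho_1$ extends smoothly over $S$. For large $K$, the functions
\[
\rho=\rho_1+K\psi,\qquad u=\rho-\log(-\psi)
\]
are therefore strictly plurisubharmonic near $S\cup Y$. The function $u$ tends to $\infty$ at $S\cup Y$. Near infinity it increases along a vector field $V$ that is a sum of cutoffs of $-|w|\p_{|w|}$ and $-t\p_t$. So $\lambda_u=-du\circ J_0$ defines a convex end of $Z$.

\textsl{Step 3: Two taming conditions.}
Let $J$ equal $J_0$ near $S\cup Y$. We claim that $J$ is admissible if and only if it is tamed on $Z$ by some $d\lambda$ with $\lambda=\lambda_u$ near infinity. Fix a convex function $\kappa$ that vanishes on $(-\infty,0]$, has positive slope on $(0,\infty)$, and has slope $1$ on $[1,\infty)$.

If $J$ is admissible, its taming form equals some $d\lambda'$ on $Z$. Take
\[
\lambda=\epsilon\chi\lambda'-d\big(\kappa(u-c)\big)\circ J .
\]
Here $c$ is large, $\chi$ has compact support and equals $1$ on the compact region bounded by $\{u=c+1\}$, and $\epsilon$ is small.

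Conversely, suppose $\lambda$ is given. Choose a thin neighborhood of $S\cup Y$ on which $J=J_0$. For suitable constants $K'\gg0$ and $c'$, the function $v=\rho+K'\psi+c'$ is at least $2$ on $Y$ and negative on the inner boundary of this neighborhood. The form $\omega_v=-d\big(d(\kappa\circ v)\circ J\big)$ extends by zero to the interior and extends smoothly over $S$. It is nonnegative on complex lines, and it tames $J$ where $v>0$. By the Poincar\'e--Lelong formula, its class is a positive multiple of the dual of $S$. So $\omega_v+\epsilon\,d(\chi\lambda)$ tames $J$ for small $\epsilon$, where $\chi$ has compact support in $Z$ and equals $1$ off $\{v>1/2\}$. This proves the claim.

It follows that $\cJ^0$ is $\Diff_c(Z)$-equivariantly weakly equivalent to the space of Liouville forms on $Z$ that equal $\lambda_u$ near infinity. Thus $\cM(\bpi)$ is weakly equivalent to the moduli space of Liouville fillings of a high level set of $u$.

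\textsl{Step 4: The contact boundary.}
For the product germ, the Liouville field of $\lambda_u$ is transverse to the faces $\{|w|=\delta\}$ and $\{t=-\delta\}$ for small $\delta$. On the first face, $\lambda_u$ is a Liouville form on $\Sigma$ plus a constant multiple of $d\arg w$. On the second, $d\lambda_u$ is positive on the pages. So $\lambda_u$ restricts to a Giroux form for $\bpi$. Giroux forms for $\bpi$ form a contractible space \cite{LVW1}, so the contact boundary is $(M,\xi)$.

For a holomorphic ruling, use its own germ. The associated Liouville form can then be taken to come from a plurisubharmonic exhaustion of $Z$ that increases along $V$ near infinity. The boundary of $\Omega$ is also transverse to $V$, so interpolating the two plurisubharmonic functions gives a Liouville homotopy.
\end{proof}

\section{Liouville fillings $\Rightarrow$ rulings}

\subsection{The Hurwitz space and the base}

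\begin{lemma}\label{lem:cone}
If $h'\in U(h,\bD)$ has the same singular values as $h$, then $h'=h$ in $\cH_B$. Each $U(h,\bD)$ is contractible. The simple rulings with $N$ singular fibers form a covering of the configuration space of $N$ points in $\mathring B$.
\end{lemma}

\begin{proof}
Let $\varphi_s$, $s\in[0,1)$, be an isotopy of $B$ that scales each $D_q$ by $1-s$ toward $q$. Composing with $\varphi_s$ does not change $h$ as a point of $\cH_B$. For $s$ near $1$, it carries $U(h,\bD)$ into any prescribed $U(h,\bD')$. This proves the first claim. It also shows that $h'\mapsto\varphi_s\circ h'$ extends continuously to $s=1$ as a contraction onto $h$.

If $h$ is simple, each $D_q$ has total weight one. A point of $U(h,\bD)$ then has one singular value in each disk. These values can be moved freely by isotopies of $B$, and they determine the point by the first claim.
\end{proof}

Let $\cM_B$ be the space of elements of $\cM(\bpi)$ together with a homeomorphism $b:B_J\to B$ that is standard near the boundary. We write $\Pi=b\circ\Pi_J$. For an open set $A\subset B$, let $\cM_B(A)\subset\cM_B$ be the open subset where all singular values of $\Pi$ lie in $A$.

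\begin{lemma}\label{lem:base}
The mapping class group of $B$ permutes the components of $\cM_B$ freely. Each of these components maps by a weak equivalence onto a component of $\cM(\bpi)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:fol}, $\cM_B$ is a principal $\Homeo_\p(B)$-bundle over a union of components of $\cM(\bpi)$. The homotopy class, relative to the boundary, of the map $\Sigma\to S\to B$ is constant on each component of $\cM_B$.

Suppose $g\in\Homeo_\p(B)$ preserves this class. Every arc in $B$ with endpoints on $\p B$ lifts through the branched cover $S\to B$. So $g$ fixes the homotopy class of every such arc, and $g$ is isotopic to the identity. The identity component of $\Homeo_\p(B)$ is weakly contractible.
\end{proof}

\subsection{Connected components}

A ruling determines an element of $\cM_B$ up to contractible choices. Extend its complex structure so that all fibers and $S$ are holomorphic. The bundle $\mathcal O(S)$ has positive degree on every component of a singular fiber, so it is positive near that fiber. Lemma~\ref{lem:patch} then shows that the extension is admissible.

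\begin{prop}\label{prop:components}
This construction gives a bijection between deformation classes of rulings with singular values in $A$ and components of $\cM_B(A)$. Every class contains simple rulings, and any two of them are joined through simple rulings.
\end{prop}

\begin{proof}
Surjectivity is Lemma~\ref{lem:approx}.

Near a singular fiber, a ruling is an iterated blowup of $\DD^2\times\CC P^1$. Move the centers of the blowups into distinct fibers, and perturb the holomorphic disks that make up $S$ generically. Condition (3) in the definition of a ruling persists, because ampleness is open. So every ruling deforms to a simple one.

Now join two simple rulings by a path in $\cM_B(A)$, and perturb $J$ generically along it, away from $S$ and $Y$. By standard transversality for simple curves, including curves with tangency conditions \cite[\S6]{CM}, each of the following has real codimension at least two:
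\begin{itemize}
\item a sphere of square at most $-2$;
\item an exceptional sphere tangent to $S$, or two exceptional spheres meeting on $S$;
\item a smooth fiber with two tangencies to $S$, or with one of higher order.
\end{itemize}
All singular fibers along the path are therefore simple. Lemma~\ref{lem:approx} turns the path into a deformation through simple rulings.
\end{proof}

Define
\[
f:\cM_B\to\cH_B
\]
by applying Lemma~\ref{lem:approx} while keeping the singular values fixed. By Proposition~\ref{prop:components} and Lemma~\ref{lem:cone}, $f$ is well defined, and
\[
\cM(h,\bD):=f^{-1}\big(U(h,\bD)\big)
\]
is the component of $\cM_B(\mathring\bD)$ that contains $h$. In particular, $f$ is continuous and a bijection on components.

We will use McCord's theorem \cite[Theorem 6]{McC}: a continuous map is a weak equivalence if it restricts to a weak equivalence over each member of a basis for the topology of the target. Since $U(h,\bD)$ is contractible, it suffices to show that $\cM(h,\bD)$ is weakly contractible for all small disk systems $\bD$.

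\subsection{Cutting along regular fibers}

The part of $h$ over $D_q$ is a ruling of a planar spinal open book $\bpi_q$, whose vertebrae are the disks $S\cap\Pi^{-1}(D_q)$. Let $\cM_q$ be its component in $\cM_{D_q}$. By Lemma~\ref{lem:base}, this is weakly equivalent to its component in $\cM(\bpi_q)$.

\begin{prop}\label{prop:cut}
If each $\cM_q$ is weakly contractible, then so is $\cM(h,\bD)$.
\end{prop}

\begin{proof}
Consider a family $(X_y,S_y,J_y,b_y)$ in $\cM(h,\bD)$, parametrized by $y\in S^k$ with $k\ge1$ and based at $h$. By compactness, all its singular values lie inside slightly smaller disks. Let $O$ be the closure of the complement of those disks. After a small isotopy of the maps $b_y$, the maps $\Pi_y$ are smooth $S^2$-bundles over $O$ that depend smoothly on $y$.

Let $E\to O$ be the corresponding part of $h$. Consider the bundle isomorphisms $\Pi_y^{-1}(O)\to E$ that are the identity near $Y$ and preserve $S$ with its framing. They exist for every $y$, because $S^k$ is connected. They form a torsor over the automorphism group of $E$.

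Every automorphism of $E$ fixes $S$ pointwise, since each component of $S\cap E$ is a covering of $O$ that reaches $Y$. So the automorphisms are the sections, trivial near $\p B$, of a bundle of groups with fiber weakly equivalent to $\Diff_\p(P)$. As $O$ is connected, these sections take values in the contractible identity components. The automorphism group is thus weakly contractible, and we can choose the isomorphisms smoothly in $y$.

The parts over the disks $D_q$ now define maps $S^k\to\cM_q$. By hypothesis these extend over the ball. Glue the extensions to the fixed bundle $E$. The identification $\Sigma\to S$ extends uniquely up to isotopy, because only disks in $S$ have been replaced.

The almost complex structures are now defined over $\bD$ for all parameters, and everywhere for parameters in $S^k$. Extend them over $E$ so that the fibers and $S$ are holomorphic, which is a contractible choice. They are admissible by Lemma~\ref{lem:patch}. This gives a null-homotopy of the family in $\cM(h,\bD)$.
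\end{proof}

\section{The Lefschetz case}

Suppose a ruling has Lefschetz type. Then every point where $S$ meets a fiber is a smooth point of a component of multiplicity one. Since $S$ meets every component, all fibers are reduced and nodal. The monodromy around a singular fiber is the positive multitwist along an allowable multicurve.

By the Riemann--Hurwitz formula, having Lefschetz type is invariant under deformation. By the definition of amenability, every ruling of a Lefschetz-amenable $\bpi$ has Lefschetz type.

\begin{lemma}\label{lem:stab}
If $\bpi$ is an ordinary planar open book obtained by positive stabilizations from one with trivial monodromy, then $\cM(\bpi)$ is weakly contractible.
\end{lemma}

\begin{proof}
Positive stabilization preserves the contact manifold. By Proposition~\ref{prop:end}, we may therefore assume that the monodromy is trivial. Each vertebra is a disk of degree one over the base. So the base is a disk, and every ruling has Lefschetz type.

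Suppose there is a vanishing cycle, and choose two components of $\p P$ that it separates. Capping all the other components gives a homomorphism from the mapping class group to $\ZZ$. It sends every positive twist to $0$ or $1$, and sends this one to $1$. That contradicts the triviality of the monodromy.

Hence there are no singular fibers. The ruling is then unique, because $\Diff_\p(P)$ has contractible components. Proposition~\ref{prop:cut}, applied to the empty disk system, completes the proof.
\end{proof}

\begin{prop}\label{prop:lef}
The map $f$ is a weak equivalence over the components of Lefschetz type.
\end{prop}

\begin{proof}
Each $\bpi_q$ is an ordinary open book whose monodromy is the multitwist along an allowable multicurve $c_q$. For any curve in $c_q$, the two adjacent regions contain components of $\p P$. So there is a properly embedded arc that crosses this curve once and misses the others. Cutting along the arc is a positive destabilization, and it leaves an allowable multicurve in a connected planar surface.

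By induction, Lemma~\ref{lem:stab} applies to $\bpi_q$. Now use Proposition~\ref{prop:cut} and McCord's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charts}]
We have just seen that the whole of $\cM(\bpi_q)$ is connected. So a point of Lefschetz type is determined by its bundle over $B\setminus Q$. Every allowable multicurve occurs, because every tree of spheres is a reduced fiber of some blowup of $\DD^2\times\CC P^1$, and we can add transverse sections at will.

By Proposition~\ref{prop:components}, a simple ruling in $U(h,\bD)$ is obtained by Hurwitz moves within the disks from one whose vanishing cycles in $D_q$ are the curves of $c_q$. These curves are disjoint and pairwise non-isotopic, so the moves only permute them. Every ruling in $U(h,\bD)$ has a simple perturbation, and is thus determined by the position of the critical value of each curve. All positions occur, since a subset of an allowable multicurve is allowable. Applying the same description to smaller disk systems shows that this bijection is a homeomorphism.
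\end{proof}

\section{The non-amenable case}

It remains to prove the following.

\begin{prop}\label{prop:local}
Let $x:X\to\DD^2$ be a holomorphic ruling whose only singular fiber is $C=x^{-1}(0)$. After shrinking the disk, its component in $\cM(\bpi)$ is weakly contractible.
\end{prop}

We will place a Lefschetz fibration between two equivalent copies of the filling, and then show that its Hurwitz space is contractible. The disk will be shrunk freely. Note that $\mathcal O(S)$ is ample over the open disk, so the complement of $S$ there is Stein.

\subsection{Two copies of the filling}

Each component $S_l$ of $S$ is a disk that meets $C$ at one point $p_l$. Near $p_l$ there are coordinates with
\[
x=u^pv^q,\qquad S_l=\{w_l=0\},\qquad w_l=v-u^a,
\]
where $p\ge0$ and $q,a\ge1$. Indeed, $S_l$ is a graph $v=u^a\cdot(\text{unit})$ over a branch of $C$, and the unit is removed by rescaling $u$ and $v$ while preserving $x$. Call $p_l$ \textbf{plain} if $p=0$ and $a=1$, and \textbf{special} otherwise.

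At a plain point, $dx$ and $dw_l$ are independent off $C$, and we put $\theta_l=1/(2q)$. At a special point, we put $\theta_l=a/(p+qa)$. There the two differentials are dependent off $C$ only along the curve $\{pv+qau^a=0\}$. On this curve, $|w_l|=\kappa_l|x|^{\theta_l}$ for a constant $\kappa_l>0$.

Fix $c>0$ with $2c<\kappa_l$ for all special points, and fix a small $r_0$. For $r\ll r_0$ and $k>0$, define
\[
\Psi=\max\Big\{\log\frac{|x|}{r},\ \ k\log\frac{c\,r^{\theta_l}}{|w_l|},\ \ -k\Big\},
\]
where the $l$th term is included only near $S_l$. This function is plurisubharmonic. Put
\begin{align*}
\Omega^-&=\{\Psi\le0\}=\{|x|\le r,\ |w_l|\ge c\,r^{\theta_l}\},\\
\Omega^+&=\{\Psi\le\log(r_0/r)\}=\{|x|\le r_0,\ |w_l|\ge\delta_l\}.
\end{align*}
The radii $\delta_l$ tend to zero as $k\to0$.

Where two terms attain the maximum in the region $\{\Psi\ge0\}$, we have $|w_l|\le c|x|^{\theta_l}$, so their differentials are independent. Regularize the maximum and add a small strictly plurisubharmonic function. The result has no critical points between $\Omega^-$ and $\Omega^+$, so the cobordism between them is trivial. By Proposition~\ref{prop:end}, it suffices to show that $\Symp_\p(\Omega^-)$ is weakly contractible.

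\subsection{A second fibration}

Let $C_v$ be the components of $C$, and let $\val(v)$ be their valences in the dual tree. Induction on blowups gives $C_v^2+\val(v)\le1$.

Let $k_v$ be the number of special points on $C_v$ that are smooth points of $C$. Each of them contributes at least $2$ to $S\cdot C_v$, and $S$ meets $C_v$. So $S\cdot C_v\ge k_v+1$, and
\[
t_v:=S\cdot C_v-C_v^2-\val(v)\ \ge\ k_v .
\]
Let $T$ be a union of small disks transverse to $C$, with $t_v$ of them on $C_v$. We take the disk $\{u=0\}$ at each smooth special point, and place the others at generic points.

The divisor $C_{\rm red}+T-S$ has degree zero on every $C_v$. Over the open disk we have $H^1(X,\mathcal O)=0$, so it is the divisor of a meromorphic function $g$. In the same way, there is a meromorphic function $H$ with divisor $T'-S$, where $T'$ is a union of generic transverse disks. Put $g_\epsilon=g+\epsilon H$.

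\begin{lemma}\label{lem:small}
As $r\to0$, the maximum of $|g|$ on $\Omega^-$ tends to zero.
\end{lemma}

\begin{proof}
This is clear away from the points $p_l$, since $g$ vanishes on $C$.

Near a plain point, $g$ is a unit times $v/w_l$, and $|v/w_l|\le r^{1/(2q)}/c$ on $\Omega^-$.

Near a special point, $g$ is a unit times $uv/w_l$. Put $z=v/u^a$. On $\Omega^-$ we have $|w_l|\ge c|x|^{\theta_l}$, which says that $|z-1|\ge c|z|^{q\theta_l}$. So $z$ stays a fixed distance from $1$, and $v/w_l=z/(z-1)$ is bounded independently of $r$. Hence $|g|\le\text{const}\cdot|u|$, which is small near $p_l$.
\end{proof}

Choose $r_1<r_0$. Then choose $R$, $r$, $\epsilon$, $\delta$ and $k$ in this order, each small compared with the preceding ones. By Lemma~\ref{lem:small}, the analytic polyhedron
\[
\Omega'=\{|g_\epsilon|\le R,\ |x|\le r_1,\ |w_l|\ge\delta\}
\]
contains $\Omega^-$ in its interior and lies in the interior of $\Omega^+$.

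\begin{lemma}\label{lem:blocks}
The map $g_\epsilon:\Omega'\to\{|\zeta|\le R\}$ is a Lefschetz fibration with planar fiber $P'$, bounded by an ordinary open book. Its vanishing cycles lie in disjoint subsurfaces of $P'$, called \textbf{blocks}, with one block for each node of $C\cup T$.
\begin{enumerate}
\item At a node not on $S$, the block is an annulus, and its core is the only vanishing cycle.
\item At a special point, the block is an annulus with $a+1$ holes. It contains $a+1$ vanishing cycles, and the $j$th encloses the inner boundary and the $j$th hole. The $j$th hole is joined to the outer boundary by an arc that crosses the $j$th cycle once and misses the others.
\end{enumerate}
Each plain point and each disk of $T$ contributes one further component of $\p P'$.
\end{lemma}

\begin{proof}
Away from the nodes and the points $p_l$, the set $\Omega'$ is a thin neighborhood of $C\cup T$ on which $g_\epsilon$ is a submersion. Along $T$, the fibers end transversely on $\{|x|=r_1\}$. A node not on $S$ is a nondegenerate critical point of $g$, and it persists. A plain point gives one simple base point of $g_\epsilon$, and hence one boundary circle on $\{|w_l|=\delta\}$.

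At a special point, write $g=E\,uv/w_l$ with $E$ a unit. Replace $(u,v)$ by $(Eu,E^av)$ and put $w=v-u^a$. Then
\[
g_\epsilon=u+\frac{u^{a+1}+\epsilon\, e(u,w)}{w},
\]
where $e$ is holomorphic and $e(0)\ne0$.

Suppose first that $e$ is constant. The fiber over $\zeta$ is then $w(\zeta-u)=u^{a+1}+\epsilon e$. It is singular exactly when $\zeta$ is one of the roots $u_j$ of $u^{a+1}=-\epsilon e$. The fiber over $0$ projects to a disk in the $u$-plane, with holes at the base points $u_j$. There is one more hole at $u=0$, where the fiber continues along the branch $\{u=0\}$. The vanishing cycle for the straight path from $0$ to $u_j$ encloses the segment between these two points. The radial arcs running outward from the $u_j$ are as stated in (2).

In general, deform $e$ linearly to $e(0)$. The critical points satisfy
\[
w=-(a+1)u^a-\epsilon\,\p_ue,\qquad u^{a+1}=-\epsilon\,(e-w\,\p_we).
\]
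So $u=O(\mu)$ and $w=O(\mu^a)$, where $\mu^{a+1}=\epsilon$. After rescaling $u$ and $w$ by these factors, $g_\epsilon/\mu$ converges to the model with constant $e$ as $\epsilon\to0$. Throughout the deformation there are therefore exactly $a+1$ nondegenerate critical points with distinct values, and $a+1$ simple base points. So the monodromy is that of the model.

Finally, $P'$ is planar, because it is assembled from planar pieces along the dual tree of $C\cup T$.
\end{proof}

Blowing up the base points and capping the ends along $T$ turns $\Omega'$ into a holomorphic ruling of Lefschetz type. The tubes that we remove to recover $\Omega'$ are holomorphic products, so their widths are irrelevant. By Propositions~\ref{prop:end} and~\ref{prop:lef}, $B\Symp_\p(\Omega')$ is weakly equivalent to the component $\cH'$ of this ruling in its Hurwitz space.

\begin{lemma}\label{lem:product}
The space $\cH'$ is weakly contractible.
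\end{lemma}

\begin{proof}
We first check that $P'$ has boundary components on both sides of each block. A side without boundary contains no disk of $T$, and no point $p_l$ other than that of the block. Since every component of $C$ meets $S$, the side is then a single component $C_v$ through that point. If the point is a node of $C$, this requires $t_v=0$, whereas $t_v=S\cdot C_v-C_v^2-1\ge1$. If it is a smooth point of $C$, this requires $t_v=1$, whereas $C=C_v$ and $t_v=a\ge2$. So both sides have boundary. In particular, curves in a block that are isotopic in $P'$ are isotopic in the block.

Regard each block $\beta$ as the fiber of its own Lefschetz fibration over the disk, and let $\cH_\beta$ be its Hurwitz space. By Lemma~\ref{lem:blocks}, the boundary of this fibration is obtained by positive stabilizations from an open book with trivial monodromy. So $\cH_\beta$ is weakly contractible, by Lemma~\ref{lem:stab} and Proposition~\ref{prop:lef}.

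Hurwitz moves preserve the partition of the boundary circles defined by each vanishing cycle. The partitions of two different cycles in one block cross, both in the block and in $P'$. These cycles therefore always intersect, and their critical values never collide.

On the other hand, choose one vanishing cycle from each block, after any Hurwitz moves within the blocks. We claim that the resulting multicurve is allowable in $P'$. Its complementary regions correspond to the components of $C\cup T$. The region of a disk of $T$ contains a boundary circle. The region of $C_v$ contains one because $C_v$ passes through some $p_l$: a plain point gives a hole, and a vanishing cycle at a special point leaves at least one hole of its block on each side. This proves the claim. In particular, cycles from different blocks are never isotopic.

By Theorem~\ref{thm:charts}, superimposing the monodromies now defines a map
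\[
\prod_\beta\cH_\beta\to\cH'.
\]
It is injective, because each vanishing cycle determines its block and its isotopy class in that block. In the charts of Theorem~\ref{thm:charts}, it is a local homeomorphism.

Its image is also closed. Suppose a chart $U(h,\bD)$ meets the image. Then all the curves of the multicurves $c_q$ come from blocks. Each $c_q$ has at most one curve from each block, because its curves are disjoint. So $h$ is in the image. The map is thus a homeomorphism.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
After rounding corners, each of $\Omega^-\subset\Omega'\subset\Omega^+$ is a sublevel set of a strictly plurisubharmonic function on $\Omega^+$. Take regularized maxima of the smoothed $\Psi$ with steep affine functions of the defining functions of $\Omega'$ and $\Omega^+$. This gives a single strictly plurisubharmonic function having all three domains as regular sublevel sets.

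Linear interpolation with $\Psi$ shows that the cobordism from $\p\Omega^-$ to $\p\Omega^+$ is still Liouville homotopic to a trivial one. Extension by the identity therefore gives homomorphisms
\[
\Symp_\p(\Omega^-)\to\Symp_\p(\Omega')\to\Symp_\p(\Omega^+)
\]
whose composition is a weak equivalence. The middle group is weakly contractible by Lemma~\ref{lem:product}, and hence so is $\Symp_\p(\Omega^-)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:local} and~\ref{prop:cut}, $\cM(h,\bD)$ is weakly contractible for every ruling $h$ and all sufficiently small round disk systems $\bD$. By Lemma~\ref{lem:cone} and McCord's theorem, $f:\cM_B\to\cH_B$ is a weak equivalence for every $B$.

Choose one component from each orbit of the mapping class group of each $B$. Lemma~\ref{lem:base} and Proposition~\ref{prop:end} then give
\[
\cH(\bpi)\simeq\cM(\bpi)\simeq\cL(M,\xi).\qedhere
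\]
\end{proof}

\end{document}
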